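# Hereditary 2-colourability implies polychromatic $k$-colourability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every vertex subset $X$ of a hypergraph can be 2-coloured so that each edge with at least $h$ vertices in $X$ receives both colours. We prove that the vertices can then be $k$-coloured so that every edge of size at least $k^{O(h^2\log^2h)}$ receives all $k$ colours. This proves the conjecture of Pach, Pálvölgyi and Tóth that $m_2<\infty$ implies $m_k<\infty$ for hereditary hypergraph families. The conjecture was known only for $m_2=2$, by a theorem of Berge from 1972. The proof replaces shallow hitting sets, which need not exist, by partitions into boundedly many shallow sets. We also determine asymptotically the shallow hitting threshold of regular hypergraphs studied by Planken and Ueckerdt.

## 1. Introduction

A *$t$-shallow hitting set* meets every edge of a hypergraph in at least one and at most $t$ vertices. Planken and Ueckerdt [13] studied these sets, in dual form, for regular hypergraphs. Their main use, as in the companion paper [14] and earlier in [9, 16], is to construct *polychromatic* colourings, in which every edge contains every colour. Dually, one splits a multiple covering into many coverings. We settle the basic general question about such colourings: does splitting into two imply splitting into many?

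All hypergraphs are finite, $\log$ has base 2, and partitions may have empty parts. For a hypergraph $H=(V,E)$, let $m_k(H)$ be the least positive integer $m$ with the following property:

> Every $X\subseteq V$ has a $k$-colouring in which $e\cap X$ contains all $k$ colours whenever $e\in E$ and $|e\cap X|\ge m$.

Clearly $m_k(H)\le |V|+1$, and $m_k(H)$ is nondecreasing in $k$. It does not increase when we pass to a *trace* $(X,\{e\cap X:e\in E\})$.

A family $\mathcal F$ of hypergraphs is *hereditary* if it is closed under taking traces and deleting edges. For such a family, $m_k(\mathcal F)=\sup_{H\in\mathcal F}m_k(H)$ is the least $m$ such that every member whose edges all have size at least $m$ has a polychromatic $k$-colouring.

**Conjecture** (Pach, Pálvölgyi and Tóth [11]; see [6, Section 2.1]). *If $\mathcal F$ is hereditary and $m_2(\mathcal F)<\infty$, then $m_k(\mathcal F)<\infty$ for every $k$.*

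### Previous results

Berge [3] proved that $m_2=2$ implies $m_k=k$. As the recent survey [6] records, the conjecture was known for no other value of $m_2$.

Polynomial bounds on $m_k$ have been derived from $m_2<\infty$ under geometric assumptions. Keszegh and Pálvölgyi [8] did this for homothets of convex polygons, and Cardinal, Knauer, Micek and Ueckerdt [5] for octants.

For general hereditary families, Pálvölgyi [12] recently gave examples with $m_3\ge(8/3-o(1))m_2$. The same paper proves a fractional counterpart of the conjecture: the weighted transversal problem has integrality gap at most $5000\,m_2$.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for all integers $h,k\ge2$, every hypergraph $H$ with $m_2(H)\le h$ satisfies*
$$m_k(H)\le k^{C(h\log h)^2}.$$
*In particular the conjecture holds, and $m_k(\mathcal F)$ grows at most polynomially in $k$.*

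Taking the members of a covering as vertices, with one edge for each point, gives the following consequence. It needs no geometric hypothesis.

**Corollary 2.** *Let $\mathcal C$ be any collection of sets. Suppose that, for every set $P$, every finite $h$-fold covering of $P$ by members of $\mathcal C$ splits into two coverings of $P$. Then, for every $P$, every finite $\lceil k^{C(h\log h)^2}\rceil$-fold covering of $P$ by members of $\mathcal C$ splits into $k$ coverings of $P$.*

The main step is a structure theorem. It partitions the vertices into shallow sets, which are not required to be hitting.

**Theorem 3 (shallow partitions).** *Let $h,t\ge2$ and $J\ge1$ be integers, let $Q=t^{16h^2}$, and let $n\ge Q$. If $m_2(H)\le h$, then $V$ has a partition into $JQ$ parts such that every edge $e$ with $n\le|e|<2^Jn$ has fewer than $|e|/t$ vertices in each part.*

Shallow hitting sets themselves are not available in this generality.

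**Proposition 4.** *For every even $m\ge 2$ there is an $m$-uniform hypergraph $H$ with $m_2(H)\le3$ that has no $(m/2)$-shallow hitting set.*

Finally, we return to the main open problem of [13]. Let $t(r)$ be the least $t$ such that every $r$-uniform regular hypergraph of positive degree has an edge set covering each vertex between $1$ and $t$ times. Parallel edges are allowed. Planken and Ueckerdt proved $\lfloor\log(r+1)\rfloor\le t(r)\le(\mathrm e+o(1))r$. Alon, Haxell, Milojević and Verstraëte [1] improved the upper bound to $100\ln r$.

**Theorem 5.** *$t(r)=(\mathrm e+o(1))\ln r$. The lower bound holds even for $r$-partite hypergraphs.*

### Outline

To prove Theorem 3, we apply the 2-colouring hypothesis to a sparse random set and reveal the coloured set one vertex at a time. An entropy argument finds a large monochromatic subset whose conditional inclusion probabilities stay small. This subset rarely has $h$ vertices in one edge. A martingale inequality shows that this forces the vertices of an edge to influence each other substantially. However, the total influence on any one vertex is bounded. A majority colouring of the resulting weighted digraph gives the partition.

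The idea of colouring a random sample and paying one bit per sampled vertex, in order of weight, also appears in [12].

Section 4 deduces the conjecture, Section 5 makes the bound polynomial, and Section 6 proves Proposition 4 and Theorem 5.

## 2. Two lemmas on random sets

In this section $V=\{1,\dots,N\}$, and all probability spaces are finite. Call a random set $A\subseteq V$ *$b$-bounded* if there is a filtration $\mathcal G_0\subseteq\dots\subseteq\mathcal G_N$, with $\mathcal G_0$ trivial, such that for every $v$ the event $\{v\in A\}$ lies in $\mathcal G_v$ and
$$a_v:=\Pr(v\in A\mid\mathcal G_{v-1})\le b .$$

**Lemma 6.** *Let $d(1)\ge\dots\ge d(N)\ge0$, and write $d(U)=\sum_{v\in U}d(v)$. Let $X$ contain each vertex independently with probability $p\in(0,1)$. Let $\chi_X:X\to\{1,2\}$ be a colouring that depends arbitrarily on $X$. Then there is a $12p$-bounded random set $A\subseteq X$, always monochromatic under $\chi_X$, with $\mathbb E\,d(A)\ge p\,d(V)/4$.*

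*Proof.* Put $Y_v=\chi_X(v)$ for $v\in X$, and $Y_v=0$ otherwise. Let $\mathcal G_v$ be generated by $Y_1,\dots,Y_v$, and let $x_v=\Pr(v\in X\mid\mathcal G_{v-1})$. Then $\mathbb Ex_v=p$.

Write $\mathsf H$ for entropy and $\eta$ for the binary entropy function, both with natural logarithms. Revealing first whether $v\in X$, and then its colour, gives
$$\mathsf H(Y_v\mid Y_1,\dots,Y_{v-1})\le\mathbb E\,\eta(x_v)+p\ln2 .$$
The variables $Y_1,\dots,Y_j$ determine $X\cap\{1,\dots,j\}$, so their joint entropy is at least $j\eta(p)$. Put $I_v=\eta(p)-\mathbb E\,\eta(x_v)$. The chain rule gives $\sum_{v\le j}I_v\le jp\ln2$ for every $j$. Multiply this by $d(j)-d(j+1)\ge0$, where $d(N+1)=0$, and sum over $j$. We obtain
$$\sum_v d(v)I_v\le p\,d(V)\ln2. \tag{1}$$

Since $\mathbb Ex_v=p$, we have $I_v=\mathbb E\,\kappa(x_v)$, where
$$\kappa(x)=x\ln\frac xp+(1-x)\ln\frac{1-x}{1-p}\ge0 .$$
The second term is at least $(1-x)\ln(1-x)\ge-x$. Hence for $x>12p$ we have $\kappa(x)\ge x(\ln12-1)\ge2x\ln2$. Therefore
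$$\Pr(v\in X,\ x_v>12p)=\mathbb E\big[x_v\mathbf 1_{x_v>12p}\big]\le\frac{I_v}{2\ln2}.$$
By (1), the set $X'=\{v\in X:x_v\le12p\}$ satisfies $\mathbb E\,d(X')\ge p\,d(V)/2$.

For some fixed $c\in\{1,2\}$, the set $A=\{v\in X':Y_v=c\}$ thus has $\mathbb E\,d(A)\ge p\,d(V)/4$. The event $\{v\in A\}$ lies in $\mathcal G_v$, and $a_v\le x_v\mathbf 1_{x_v\le12p}\le12p$. ∎

A *weighting* is a function $w:V\times V\to[0,\infty)$ such that $w(u,u)=0$ and $\sum_vw(u,v)\le1$ for every $u$. Write
$$w(u,S)=\sum_{v\in S}w(u,v),\qquad w(S)=\sum_{u\in S}w(u,S).$$
The next lemma says that a bounded random set has almost as many $h$-subsets inside $S$ as a Poisson process of the same mean would have, unless $w(S)$ is large.

**Lemma 7.** *For every $b$-bounded random set $A$, with $b>0$, there is a weighting $w$ such that, for all $h\ge2$ and all $S\subseteq V$ with $b|S|\le1$,*
$$\mathbb E\binom{|A\cap S|}{h}\ge\frac{(\mathbb E|A\cap S|)^h}{h!}-4b-13\sqrt{b\,w(S)} .$$

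*Proof.* For $v<u$, put
$$\Delta_{v,u}=\mathbb E[a_u\mid\mathcal G_v]-\mathbb E[a_u\mid\mathcal G_{v-1}],\qquad w(u,v)=b^{-2}\,\mathbb E\Delta_{v,u}^2 .$$
Put $w(u,v)=0$ for $v\ge u$. Martingale differences are orthogonal, so $\sum_{v<u}\mathbb E\Delta_{v,u}^2=\operatorname{Var}(a_u)\le b^2$. Thus $w$ is a weighting.

**A potential.** Fix $S$ and define
$$\xi_v=\mathbf 1_{v\in A},\qquad Z_v=\sum_{u\in S,\,u\le v}\xi_u,\qquad M_v=\sum_{u\in S,\,u>v}\mathbb E[a_u\mid\mathcal G_v].$$
Then $0\le M_v\le1$, $M_0=\mathbb E|A\cap S|$ and $M_N=0$. Successive conditioning gives
$$\mathbb E\,2^{Z_v}\le(1+b)^{|S|}\le\mathrm e,\qquad \mathbb E\,4^{Z_v}\le(1+3b)^{|S|}\le\mathrm e^3. \tag{2}$$

For an integer $z\ge0$ and $y\in[0,1]$, let $\Phi_j(z,y)$ be the coefficient of $x^j$ in $(1+x)^z\exp(yx)$. This is a polynomial in $y$ with nonnegative coefficients, so it is convex on $[0,1]$. Moreover,
$$\partial_y\Phi_j=\Phi_{j-1},\qquad \Phi_j(z+1,y)=\Phi_j(z,y)+\Phi_{j-1}(z,y),\qquad 0\le\Phi_j(z,y)\le\mathrm e\,2^z .$$
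Let $\Psi_v=\Phi_h(Z_v,M_v)$. Its first and last values are
$$\Psi_0=\frac{(\mathbb E|A\cap S|)^h}{h!},\qquad \Psi_N=\binom{|A\cap S|}{h}.$$

**One step.** If $v\notin S$, then $Z_v=Z_{v-1}$ and $\mathbb E[M_v\mid\mathcal G_{v-1}]=M_{v-1}$. Jensen's inequality gives $\mathbb E\Psi_v\ge\mathbb E\Psi_{v-1}$.

Now let $v\in S$. Put $z=Z_{v-1}$ and $y=M_{v-1}-a_v=\mathbb E[M_v\mid\mathcal G_{v-1}]$. Both are $\mathcal G_{v-1}$-measurable. Put
$$\Gamma_v=M_v-y=\sum_{u\in S,\,u>v}\Delta_{v,u},$$
and abbreviate $\Phi_j(z,y)$ to $\Phi_j$. Convexity gives
$$\begin{aligned}\Psi_v&\ge\Phi_h(z+\xi_v,y)+\Gamma_v\Phi_{h-1}(z+\xi_v,y)\\&=\Phi_h+(\xi_v+\Gamma_v)\Phi_{h-1}+\xi_v\Gamma_v\Phi_{h-2}.\end{aligned}$$
Taylor's theorem gives
$$\Psi_{v-1}=\Phi_h(z,y+a_v)\le\Phi_h+a_v\Phi_{h-1}+\tfrac12b^2\,\mathrm e\,2^z .$$
Since $\mathbb E[\xi_v+\Gamma_v\mid\mathcal G_{v-1}]=a_v$, the terms containing $\Phi_{h-1}$ cancel in expectation. Using (2), we get
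$$\mathbb E\Psi_{v-1}-\mathbb E\Psi_v\le\tfrac12\mathrm e^2b^2+\mathrm e\,\mathbb E\big[2^{Z_{v-1}}\xi_v|\Gamma_v|\big]. \tag{3}$$

**Summing the errors.** By (2) and $b|S|\le1$,
$$\sum_{v\in S}\mathbb E\big[4^{Z_{v-1}}\xi_v\big]=\sum_{v\in S}\mathbb E\big[4^{Z_{v-1}}a_v\big]\le\mathrm e^3 .$$
Each $\Gamma_v$ is a sum of at most $|S|$ terms, so
$$\sum_{v\in S}\mathbb E\Gamma_v^2\le|S|\,b^2w(S)\le b\,w(S).$$
Sum (3) over $v\in S$ and apply the Cauchy–Schwarz inequality. This gives
$$\Psi_0-\mathbb E\Psi_N\le\tfrac12\mathrm e^2b+\mathrm e^{5/2}\sqrt{b\,w(S)}\le 4b+13\sqrt{b\,w(S)}.\qquad∎$$

## 3. Shallow partitions

Fix integers $h,t\ge2$ and a hypergraph $H=(V,E)$ with $m_2(H)\le h$. Put
$$\alpha=\frac1{h!\,(8t)^{h(h+1)}} .$$

**Lemma 8.** *Let $n\ge1/\alpha$. Let $\mathcal S$ consist of all sets of size at least $n/t$ that are contained in an edge of size less than $2n$. There is a weighting $w$ with $w(S)\ge\alpha^2n/40$ for every $S\in\mathcal S$.*

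*Proof.* We may assume $\mathcal S\ne\emptyset$. The weightings form a compact convex set, and $w(S)$ is linear in $w$. By the minimax theorem, it suffices to find, for each probability distribution $\mu$ on $\mathcal S$, a weighting with
$$\overline w:=\sum_S\mu(S)w(S)\ge\alpha^2n/40 .$$

Fix $\mu$. Let $d(v)=\sum_{S\ni v}\mu(S)$, so that $d(V)\ge n/t$. Number the vertices in nonincreasing order of $d$. Put
$$p=\frac{(8t)^{-h}}{2n},\qquad b=12p\le\frac1{42n}.$$
For each $X\subseteq V$, fix a colouring $\chi_X$ witnessing $m_2(H)\le h$. Let $X$ be $p$-random. Take $A$ from Lemma 6, and then $w$ from Lemma 7. We have
$$\sum_S\mu(S)\,\mathbb E|A\cap S|=\mathbb E\,d(A)\ge\frac{pn}{4t}=(8t)^{-h-1}. \tag{4}$$

Let $S\in\mathcal S$, and let $e\supseteq S$ be an edge with $|e|<2n$. If $|A\cap S|\ge h$, then $X\cap e$ contains both colours. Since $A$ is monochromatic, it follows that $|X\cap e|\ge|A\cap S|+1$. In every case, therefore,
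$$\binom{|A\cap S|}h\le\binom{|X\cap e|}{h+1}.$$
Taking expectations,
$$\mathbb E\binom{|A\cap S|}h\le\frac{(2np)^{h+1}}{(h+1)!}=\frac\alpha{h+1}\le\frac\alpha3. \tag{5}$$

Every $S\in\mathcal S$ has $b|S|\le1$, so we may average Lemma 7 over $\mu$. Using (4), (5), the convexity of $x^h$ and the concavity of $\sqrt x$, we get
$$\frac\alpha3\ge\alpha-4b-13\sqrt{b\,\overline w}.$$
Since $n\ge1/\alpha$, we have $4b\le\alpha/3$. Hence $\overline w\ge\alpha^2/(39^2b)\ge\alpha^2n/40$. ∎

The next lemma is a weighted form of the majority colouring theorem of Girão, Kittipassorn and Popielarz [7] and Knox and Šámal [10]. We include its short proof.

**Lemma 9.** *For every weighting $w$ and integer $q\ge1$, there is a partition of $V$ into $q$ parts such that $w(u,P)\le4/q$ for every part $P$ and every $u\in P$.*

*Proof.* Assume $|V|\ge2$. Increase all off-diagonal entries of $w/2$ to obtain a stochastic matrix $w'$ with zero diagonal and positive off-diagonal entries. It has a positive stationary distribution $\pi$.

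Give the pair $\{u,v\}$ the cost $\pi_uw'(u,v)+\pi_vw'(v,u)$. The pairs containing $u$ have total cost $2\pi_u$. Choose a partition into $q$ parts that minimises the total cost of pairs inside parts. Moving $u$ cannot lower this cost, so the pairs joining $u$ to its own part $P$ cost at most $2\pi_u/q$. Thus $w'(u,P)\le2/q$, and $w(u,P)\le4/q$. ∎

**Proof of Theorem 3.** Since $h,t\ge2$,
$$\frac{320}{\alpha^2}=320\,(h!)^2(8t)^{2h(h+1)}\le t^{3h^2}\,t^{h^2}\,t^{12h^2}=Q .$$
In particular $n\ge1/\alpha$. For $0\le j<J$, let $w_j$ be the weighting given by Lemma 8 for $n_j=2^jn$. Apply Lemma 9 to $w=J^{-1}\sum_jw_j$, with $q=JQ$.

Suppose that $n_j\le|e|<2n_j$ and that some part $P$ has $|e\cap P|\ge|e|/t$. Then $S=e\cap P$ satisfies $w_j(S)\ge\alpha^2n_j/40$ and $|S|<2n_j$. So some $u\in S$ has $w_j(u,S)>\alpha^2/80$. This gives
$$w(u,P)>\frac{\alpha^2}{80J}\ge\frac4q,$$
a contradiction. ∎

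## 4. Proof of the conjecture

In this section and the next, fix $H=(V,E)$ with $m_2(H)\le h$, and write $m_k=m_k(H)$. These numbers are finite because $H$ is finite. We must bound them independently of $H$.

Theorem 3 handles only $J$ dyadic ranges of edge sizes. We handle all larger edges by a polychromatic colouring with more colours. The resulting inequality bounds one threshold using only the *logarithm* of a later threshold, which is enough to close the argument.

**Lemma 10.** *Let $t\ge2$ and $s,J\ge1$ be integers, and put $q=J(2t)^{16h^2}$. Suppose that $m_{tqs}\le2^J$. Then every $X\subseteq V$ has a partition into $tq$ parts such that every edge $e$ with $|e\cap X|\ge2tqs$ has at least $s$ vertices in each of at least $t$ parts.*

*Proof.* Passing to a trace, assume $X=V$. Let $n=2tqs$. Theorem 3, with $2t$ in place of $t$, gives a partition $\mathcal P$ into $q$ parts.

Take a $tqs$-colouring that is polychromatic on all edges of size at least $2^J$. Merge its colours in groups of $qs$ to get a partition $\mathcal R$ into $t$ parts. We use the common refinement of $\mathcal P$ and $\mathcal R$.

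If $|e|\ge2^Jn$, then $e$ has at least $qs$ vertices in each part of $\mathcal R$. Each of these $t$ parts therefore contains a refined part with at least $s$ vertices of $e$.

If $n\le|e|<2^Jn$, then the refined parts with fewer than $s$ vertices of $e$ together contain fewer than $tqs\le|e|/2$ of its vertices. Every refined part contains fewer than $|e|/(2t)$ of its vertices. So at least $t$ refined parts contain at least $s$. ∎

We also use the standard doubling step, as in [5, 8].

**Lemma 11.** *Given a $k$-colouring of $X\subseteq V$, there is a $2k$-colouring of $X$ that is polychromatic on every edge having at least $h$ vertices of each original colour.*

*Proof.* Split each colour class in two, using $m_2\le h$. ∎

Put $B=(2h)^{16h^2+1}$. For all positive integers $k$ and $J$,
$$m_{BJm_k}\le2^J\quad\Longrightarrow\quad m_{2k}\le BJm_k. \tag{6}$$
Indeed, given $X$, apply Lemma 10 with $t=h$ and $s=m_k$, so that $2tqs=BJm_k$. Colour each part with the same $k$ colours, as in the definition of $m_k$. An edge with at least $BJm_k$ vertices in $X$ sees all colours in each of $h$ parts. Now apply Lemma 11.

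**Proposition 12.** *There is a positive integer $a<1+\log B$ such that $\log m_{2^i}\le ai^2$ for all $i\ge1$.*

*Proof.* Let $a$ be the least positive integer such that $\log m_{2^i}\le ai^2$ for all $i\ge1$. It exists because $m_k\le|V|+1$ for all $k$.

Suppose that $a\ge1+\log B$. In particular $a>100$. We show by induction that
$$\log m_{2^i}\le(a-1)i^2\qquad\text{for all }i\ge1,$$
contradicting the choice of $a$.

For $i=1$ this holds because $m_2\le h\le B$. Assume it holds for $i$, and put $k=2^i$ and $J=2^{ai}$. Then $BJm_k\le2^{3ai^2}$. By the definition of $a$,
$$\log m_{BJm_k}\le a(3ai^2)^2\le9(ai)^4\le2^{ai}=J .$$
Hence (6) applies and gives
$$\log m_{2^{i+1}}\le(a-1)+ai+(a-1)i^2\le(a-1)(i+1)^2.\qquad∎$$

Since $B$ depends only on $h$, Proposition 12 already proves the conjecture.

## 5. A polynomial bound

We first show that a colouring in which edges see nearly all colours can be turned into a polychromatic one.

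**Lemma 13.** *Let $D\ge0$ be an integer. Given a colouring of $X\subseteq V$ with $(4h)^D$ colours, there is a $2^D$-colouring of $X$ that is polychromatic on every edge missing fewer than $(3h)^D$ of the original colours.*

*Proof.* We use induction on $D$. The case $D=0$ is trivial.

For $D\ge1$, divide the original colours into $4h$ groups of size $(4h)^{D-1}$. Apply the induction hypothesis to the vertex set of each group, always with the same $2^{D-1}$ new colours.

Consider an edge missing fewer than $(3h)^D$ original colours. There are fewer than $3h$ groups in which it misses at least $(3h)^{D-1}$ colours. So it sees all new colours in each of at least $h$ groups. Apply Lemma 11. ∎

The following is the usual random construction of a disperser; see [15].

**Lemma 14.** *Let $D\ge1$ and $t=(4h)^D$. Let $N\ge t$ and $L\ge(4/3)^D\ln(2N)$ be integers. There is a map $\phi:[N]\times[L]\to[t]$ such that, for every $I\subseteq[N]$ of size $t$, the set $\phi(I\times[L])$ misses fewer than $(3h)^D$ elements of $[t]$.*

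*Proof.* Choose the values of $\phi$ independently and uniformly. For a given $I$, a given set of $(3h)^D$ elements is missed with probability
$$\big(1-(3/4)^D\big)^{tL}<\exp\big(-tL(3/4)^D\big)\le(2N)^{-t}.$$
There are at most $N^t2^t$ choices of the two sets. ∎

**Proof of Theorem 1.** All implicit constants below are absolute. Let $D\ge2$ be even, and set
$$t=(4h)^D,\quad J=(2t)^{16h^2},\quad q=J^2,\quad N=tq,\quad L=2^{D/2},\quad s=m_L .$$
Put $\ell=\log J$, so that $\ell=O(Dh^2\log h)$. We have $\ell\ge256$, $\ell\ge D$ and $2N\le J^3$. Also $\ell\ge1+\log B>a$, where $a$ is given by Proposition 12.

We first check the hypothesis of Lemma 10. Proposition 12 gives $\log s\le aD^2\le\ell^3$, so $\lceil\log(tqs)\rceil\le2\ell^3$. Applying the proposition again,
$$\log m_{tqs}\le4\ell^7\le2^\ell=J .$$

The hypothesis of Lemma 14 is equivalent to $(9/8)^{D/2}\ge\ln(2N)$. Since $\ln(2N)\le3\ell=O(Dh^2\log h)$, it holds whenever $D\ge C_0\log h$, for a suitable absolute constant $C_0\ge2$. Assume this inequality.

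Given $X\subseteq V$, take the partition $X_1,\dots,X_N$ from Lemma 10. Colour each $X_i$ with $L$ colours, as in the definition of $m_L$. Then give a vertex of colour $j$ in $X_i$ the new colour $\phi(i,j)$, where $\phi$ comes from Lemma 14.

An edge with at least $2Ns$ vertices in $X$ sees all $L$ colours in each of at least $t$ parts. It therefore misses fewer than $(3h)^D$ of the $(4h)^D$ new colours. Lemma 13 now gives
$$m_{2^D}\le2Ns\le J^3\,m_{2^{D/2}} .$$

Write $f(D)=\log m_{2^D}$. We have shown that
$$f(D)\le f(D/2)+O(Dh^2\log h)\qquad\text{for even }D\ge C_0\log h .$$
Since $a=O(h^2\log h)$, Proposition 12 also gives
$$f(D)\le aD^2=O\big(D(h\log h)^2\big)\qquad\text{for }1\le D<C_0\log h .$$
Iterating the first inequality and summing a geometric series, we get $f(D)=O(D(h\log h)^2)$ whenever $D$ is a power of two.

For $k\ge2$, choose a power of two $D$ with $\log k\le D<2\log k$. Then
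$$\log m_k\le f(D)=O\big((h\log h)^2\log k\big).\qquad∎$$

## 6. Shallow hitting sets

**Proof of Proposition 4.** Let $U$ be the set of binary strings of length less than $m$. For $x\in\{0,1\}^m$, let $P_x$ be the set of its $m$ proper prefixes. Let $R_x\subseteq P_x$ consist of the prefixes that are followed by a $1$ in $x$. Call $R_x$ *short* if $|R_x|=m/2$.

The hypergraph $H$ has two disjoint copies of $U$ as its vertex set. Its edges are the sets $P_x$ in either copy, and all unions of one short set from each copy.

Given $X\subseteq U$, colour its strings in order of length. If $v\in X$ has a proper prefix in $X$, give $v$ the colour opposite to that of one such prefix. Choose a prefix followed by a $1$ in $v$ whenever possible. If $X\cap P_x$ or $X\cap R_x$ has at least two elements, then its longest element differs in colour from another of its elements. Colour both copies in this way. Among any three vertices of an edge, two lie in the same copy, so $m_2(H)\le3$.

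A hitting set $T$ must meet all short sets in at least one copy. In that copy, build $x$ bit by bit. Write $1$ exactly when the current prefix is outside $T$ and fewer than $m/2$ ones have been written. Then $R_x\cap T=\emptyset$, so $|R_x|<m/2$. It follows that $R_x=P_x\setminus T$, and hence $|P_x\cap T|>m/2$. ∎

**Proof of Theorem 5.** Fix $0<\varepsilon<1$ and let $r\to\infty$.

*Upper bound.* We use repeated sparsification, in the spirit of [1, 4]. The Lovász Local Lemma states that bad events of probability at most $\theta$ can all be avoided if each is mutually independent of all but $\Delta$ others and $\mathrm e\theta(\Delta+1)\le1$.

Start with a $d$-regular $r$-uniform hypergraph. The Beck–Fiala theorem [2] rounds any edge weights in $[0,1]$ to $\{0,1\}$ while changing each vertex sum by at most $r$. If $d>r^2$, apply it to the constant weights $r^2/d$. We may thus assume that all degrees are $(1+o(1))d$, with $d\le r^2$.

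If $d>\ln^3r$, keep each edge independently with probability $(\ln^3r)/d$. By Chernoff's bound, a given degree has relative deviation greater than $(\ln r)^{-1/2}$ from its mean with probability $\exp(-\Omega(\ln^2r))$. Here $\Delta=O(r^3)$, so the Local Lemma applies. We may now assume that all degrees are $(1+o(1))d$, with $d\le\ln^3r$.

If $d\le(1+\varepsilon)\ln r$, take all edges. Otherwise keep each edge with probability $(1+\varepsilon)(\ln r)/d$. A given degree has mean $\mu=(1+\varepsilon+o(1))\ln r$. It is zero with probability at most $\mathrm e^{-\mu}$. By Chernoff's bound, it exceeds $\mathrm e\mu$ with probability at most $\mathrm e^{-\mu}$. Now $\Delta=O(r\ln^3r)$, so the Local Lemma gives $t(r)\le\mathrm e(1+\varepsilon+o(1))\ln r$.

*Lower bound.* Let $t=\lfloor(1-\varepsilon)\mathrm e\ln r\rfloor$ and $d=\lceil\ln^3r\rceil$. Since $t^2=o(d)$, we have, uniformly for $1\le\mu\le t$ and $0\le j\le t+1$,
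$$\Pr\big(\mathrm{Bin}(d,\mu/d)=j\big)=(1+o(1))\,\mathrm e^{-\mu}\mu^j/j! .$$
Take $j=0$ if $\mu\le t/\mathrm e$, and $j=t+1$ otherwise. In the second case $\mathrm e^{-\mu}\mu^{t+1}$ is increasing for $\mu\le t$, so Stirling's formula gives the lower bound $\Omega(t^{-1/2}\mathrm e^{-t/\mathrm e})$. In both cases, for large $r$,
$$\Pr\big(\mathrm{Bin}(d,\mu/d)\notin[1,t]\big)\ge\rho:=r^{-1+\varepsilon/2}.$$

Take $r$ independent uniformly random ordered partitions of a set of size $dn$ into $n$ blocks of size $d$. Regard the $rn$ blocks as vertices, and each element as the edge formed by the $r$ blocks containing it. This hypergraph is $r$-uniform, $r$-partite and $d$-regular.

A $t$-shallow hitting edge set $M$ has size $\mu n$ for some $1\le\mu\le t$. Fix a set $M$ of such a size. Its intersection sizes with the blocks of one partition are distributed as $n$ independent $\mathrm{Bin}(d,\mu/d)$ variables, conditioned on having sum $\mu n$. This is the most likely value of the sum, so it has probability at least $1/(dn+1)$. Hence all the intersection sizes lie in $[1,t]$ with probability at most $(dn+1)\mathrm e^{-\rho n}$.

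The expected number of $t$-shallow hitting edge sets is therefore at most
$$2^{dn}(dn+1)^r\,\mathrm e^{-\rho rn}.$$
For large fixed $r$ we have $\rho r>d$, so this tends to $0$ as $n\to\infty$. Thus $t(r)>t$. ∎

## 7. What remains open

Theorem 1 does not settle the stronger quantitative questions in [6]: whether $m_k=O(k\,m_2)$, or at least whether $m_k$ is bounded by one polynomial in $k$ and $m_2$ jointly. Our exponent depends on $m_2$, and it does not improve the exponents already known for particular geometric families.

## References

1. N. Alon, P. Haxell, A. Milojević, J. Verstraëte, *Spanning subhypergraphs with degree constraints*, arXiv:2609.13002.
2. J. Beck, T. Fiala, *"Integer-making" theorems*, Discrete Appl. Math. 3 (1981).
3. C. Berge, *Balanced matrices*, Math. Programming 2 (1972).
4. B. Bollobás, D. Pritchard, T. Rothvoß, A. Scott, *Cover-decomposition and polychromatic numbers*, SIAM J. Discrete Math. 27 (2013).
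5. J. Cardinal, K. Knauer, P. Micek, T. Ueckerdt, *Making octants colorful and related covering decomposition problems*, SIAM J. Discrete Math. 28 (2014).
6. G. Damásdi, B. Keszegh, J. Pach, D. Pálvölgyi, G. Tóth, *Coloring geometric hypergraphs: a survey*, arXiv:2512.09509.
7. A. Girão, T. Kittipassorn, K. Popielarz, *Generalised majority colourings of digraphs*, arXiv:1701.03780.
8. B. Keszegh, D. Pálvölgyi, *Convex polygons are self-coverable*, Discrete Comput. Geom. 51 (2014).
9. B. Keszegh, D. Pálvölgyi, *An abstract approach to polychromatic coloring: shallow hitting sets in ABA-free hypergraphs and pseudohalfplanes*, J. Comput. Geom. 10 (2019).
10. F. Knox, R. Šámal, *Linear bound for majority colourings of digraphs*, arXiv:1701.05715.
11. J. Pach, D. Pálvölgyi, G. Tóth, *Survey on decomposition of multiple coverings*, Bolyai Soc. Math. Stud. 24 (2013).
12. D. Pálvölgyi, *Note on polychromatic coloring of hereditary hypergraph families III*, arXiv:2611.28664.
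13. T. Planken, T. Ueckerdt, *Shallow hitting edge sets in uniform hypergraphs*, arXiv:2307.05757.
14. T. Planken, T. Ueckerdt, *Polychromatic colorings of geometric hypergraphs via shallow hitting sets*, arXiv:2310.19982.
15. M. Sipser, *Expanders, randomness, or time versus space*, J. Comput. System Sci. 36 (1988).
16. S. Smorodinsky, Y. Yuditsky, *Polychromatic coloring for half-planes*, J. Combin. Theory Ser. A 119 (2012).
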